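\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\newtheorem{intromain}[introtheorem]{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{subsec}[theorem]{}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\kbar}{{\bar k}}
\newcommand{\sss}{^{\mathrm{ss}}}
\newcommand{\tor}{^{\mathrm{tor}}}
\newcommand{\rs}{^{\mathrm{rs}}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
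\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}

\title[$R$-equivalence over number fields]
{$R$-equivalence and rational parametrization\\ of linear algebraic groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a number field and let $G$ be a simply connected semisimple $k$-group.
We construct a morphism $U\to G$, where $U$ is an open subset of an affine space over $k$,
such that the map $U(k)\to G(k)$ is surjective.
In particular, $G(k)/R=1$.
This includes the anisotropic groups of type $E_6$, the case left open in earlier work.

It follows that for any connected linear $k$-group $G$ with a flasque resolution
$1\to S\to H\to G\to 1$ we have
$$
G(k)/R\cong H^1(k,S),
$$
and that every $R$-equivalence class is covered by one rational parametrization.
The proof rests on a Hasse principle for $R$-equivalence on sufficiently general maximal tori.
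\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $k$ denotes a number field, $\kbar$ an algebraic closure of $k$,
and $k_v$ the completion of $k$ at a place $v$.
Algebraic groups are linear, and reductive groups are connected.
Let $G$ be a connected group over a field $K$.
An element $g\in G(K)$ is called \emph{$R$-trivial} if there is a rational map
$\A^1_K\dashrightarrow G$, defined at $0$ and $1$, which takes these points to $1$ and $g$.
The $R$-trivial elements form a normal subgroup $RG(K)$, and we set $G(K)/R=G(K)/RG(K)$.

Colliot-Th\'el\`ene and Sansuc \cite{CTS} computed the group $T(K)/R$ for a torus $T$.
They showed also that every $R$-equivalence class in $T(K)$ is the image
of the set of $K$-points of an open subset of an affine space.
For a reductive group $G$ over a number field, Gille \cite{G97} proved that $G(k)/R$ is finite,
using a theorem of Margulis on normal subgroups.
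His work reduces the computation of $G(k)/R$ to the simply connected case,
where the expected answer is
\begin{equation}\label{eq:trivial}
G(k)/R=1 .
\end{equation}

For absolutely almost simple, simply connected groups, \eqref{eq:trivial} has been studied one type at a time.
In inner type $A$ it is Wang's theorem \cite{Wang} on $SK_1$, see \cite[\S18]{Vo}.
In outer type $A$ it follows from \cite{CM} and the unitary analogue of Wang's theorem.
For isotropic groups it follows from the solution of the Kneser--Tits problem over number fields \cite{G09}.
For the other classical types and for $E_7$, $E_8$, $F_4$, $G_2$
it follows from the projective simplicity of $G(k)$, see \cite[Ch.~9]{PR}.
Chernousov and Timoshenko \cite{ChT} treated further exceptional groups, among them the trialitarian ones.
As far as we know, \eqref{eq:trivial} has remained open for general anisotropic groups of type $E_6$,
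which occur when $k$ has a real place.
For these groups it is predicted by the Margulis--Platonov conjecture.

Our main result is stronger than \eqref{eq:trivial}.
Following \cite{CT08}, we call a connected $k$-group \emph{quasi-trivial}
if its largest reductive quotient is an extension of a quasi-trivial torus
by a simply connected semisimple group.

\begin{intromain}[Theorem~\ref{th:main}]\label{intro:main}
Let $H$ be a quasi-trivial group over a number field $k$.
Then there exist an open subset $U$ of an affine space over $k$ and a $k$-morphism $f\colon U\to H$
such that
$$
f(U(k))=H(k).
$$
\end{intromain}

We state some consequences.

\bigskip
\noindent\textbf{Simply connected groups.}
\nopagebreak

\begin{introtheorem}[Corollary~\ref{cor:sc}]\label{intro:sc}
Let $G$ be a simply connected semisimple group over a number field $k$. Then $G(k)/R=1$.
\end{introtheorem}

\begin{remarks}
(1) Main Theorem~\ref{intro:main} is an arithmetic statement.
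Baek and Merkurjev \cite{BM} have proved that $\SL_1(A)$ is not retract rational
when the index of the central simple algebra $A$ is not square-free.
For such a group the morphism $f$ has no rational section,
although it is surjective on $k$-points.
For simply connected groups, $R$-triviality over \emph{all} extensions of the base field
is equivalent to retract rationality, see Sawant \cite{Sa}.

(2) The proof uses neither the known cases of \eqref{eq:trivial}
nor any result on normal subgroups of $G(k)$.
The Margulis--Platonov conjecture would not formally imply Main Theorem~\ref{intro:main},
because it gives no bound on the degrees of the rational curves involved.
\end{remarks}

\medskip
\noindent\textbf{Arbitrary connected groups.}
Every connected $k$-group $G$ has a \emph{flasque resolution} \cite{CT08}, that is, a central extension
$$
1\to S\to H\to G\to 1
$$
with $H$ quasi-trivial and $S$ a flasque torus.

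\begin{introtheorem}[Theorem~\ref{th:general}]\label{intro:general}
Let $G$ be a connected group over a number field $k$, and let $S$ be as above.
Then the connecting map induces an isomorphism
$$
G(k)/R\overset{\sim}{\to} H^1(k,S).
$$
Every $R$-equivalence class in $G(k)$ is of the form $f(U(k))$
for a $k$-morphism $f\colon U\to G$, where $U$ is open in an affine space.
\end{introtheorem}

Over totally imaginary fields the isomorphism is known from
Gille \cite{G97}, Borovoi and Kunyavski\u\i\ \cite{BK}, and Colliot-Th\'el\`ene \cite{CT08}.
By Theorem~\ref{intro:general}, over any number field the group $G(k)/R$ is abelian
and depends only on the algebraic fundamental group $\pi_1(G)$.
Its relation with the local groups $G(k_v)/R$ is described in Corollary~\ref{cor:sequence}.

\bigskip
\noindent\textbf{A Hasse principle for maximal tori.}
To prove Main Theorem~\ref{intro:main}, we move a given element $g\in H(k)$ in a fixed rational family
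until it becomes a regular semisimple element $h$ which is $R$-trivial \emph{in its own centralizer} $T$.
We first arrange that $h\in RT(k_v)$ for all $v$.
This is done by avoiding a subset of codimension $2$, as in the fibration method, cf.~\cite{Sk}.
We then show that the map
$$
T(k)/R\to\prod_v T(k_v)/R
$$
is injective as soon as $T$ satisfies finitely many local conditions (Corollary~\ref{cor:HP}).

Forcing a large Galois group by local conditions on a torus is a standard device, see e.g.~\cite{PrR}.
The injectivity comes from a vanishing theorem for the second cohomology of a flasque lattice
(Proposition~\ref{prop:vanishing}).
It may be compared with Klyachko's theorem \cite{Kl} on generic tori,
which concerns the first cohomology of such lattices.
We prove it by lifting the simple reflections to an extension of the Weyl group, in the manner of Tits \cite{Ti66}.

\section{Preliminaries}\label{sec:prelim}

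\begin{subsec}\label{ss:tori}
Let $T$ be a torus over a field $K$ of characteristic $0$, and let
$$
1\to S\to Q\to T\to 1
$$
be an exact sequence of tori with $Q$ quasi-trivial and $S$ flasque.
By \cite[Th.~2]{CTS}, the group $RT(K)$ is the image of $Q(K)$, and $T(K)/R\cong H^1(K,S)$.
We shall use the following consequences, see \cite[\S5]{CTS}.
\begin{enumerate}
\item[(a)] The group $T(K)/R$ is killed by the degree of a splitting field of $T$.
\item[(b)] If $T$ splits over a cyclic extension of $K$, then $T(K)/R=1$.
\item[(c)] If $K$ is a local field, then $RT(K)$ is an open subgroup of finite index in $T(K)$.
\end{enumerate}
\end{subsec}

\begin{subsec}\label{ss:H}
Let $H$ be a \emph{reductive} quasi-trivial $k$-group.
Its derived group $H\sss$ is simply connected, and $H\tor=H/H\sss$ is a quasi-trivial torus.
We denote by $\nu\colon H\to H\tor$ the projection.
For a regular semisimple element $h$ of $H$, we denote by $T_h$ its centralizer; it is a maximal torus.

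Fix a maximal torus $T_0$ of $H_\kbar$ and a Borel subgroup containing it.
Let $\Lambda$ be the cocharacter group of $T_0$, let $W$ be the Weyl group,
and let $\alpha_1,\dots,\alpha_r$ be the simple roots.
We regard a root $\alpha$ as a homomorphism $\Lambda\to\Z$,
and we write $\alpha^\vee\in\Lambda$ for its coroot and $s_\alpha\in W$ for its reflection.
By a reflection we always mean some $s_\alpha$.
The group $\Gal(\kbar/k)$ acts on the based root datum of $H$ through a finite group $\Theta\subset\Aut(\Lambda)$.
We set
$$
\Gamma=W\rtimes\Theta\subset\Aut(\Lambda).
$$
Let $K$ be an extension of $k$ and let $T$ be a maximal torus of $H_K$.
Conjugating $T$ to $T_0$ over $\overline K$, we identify its cocharacter group with $\Lambda$.
The Galois action then becomes a homomorphism
$$
\rho_T\colon\Gal(\overline K/K)\to\Gamma ,
$$
well defined up to conjugation in $\Gamma$.
\end{subsec}

\begin{lemma}[well known]\label{lem:basis}
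There is a $\Theta$-stable finite set $\sM\subset\Lambda$
such that $\alpha_1^\vee,\dots,\alpha_r^\vee$ and the elements of $\sM$ form a basis of $\Lambda$.
If $H_K$ is quasi-split and $T$ is a maximal torus of a Borel subgroup of $H_K$,
then $T$ is quasi-trivial and $\nu(T(K))=H\tor(K)$.
\end{lemma}

\begin{proof}
The $\Theta$-module $\Lambda$ is an extension of the cocharacter group of $H\tor$ by the coroot lattice.
Both are permutation modules, hence the extension splits.
For $T$ as in the statement, the Galois group acts on $\Lambda$ through $\Theta$, and the second assertion follows.
\end{proof}

We consider the following condition on $H$:
\begin{equation}\label{eq:P}
\text{every root $\alpha\colon\Lambda\to\Z$ is surjective.}\tag{P}
\end{equation}

\begin{lemma}[well known]\label{lem:typeC}
We have $H=H_1\times H_2$, where $H_1$ is a $k$-rational group
and $H_2$ is a reductive quasi-trivial group satisfying \eqref{eq:P}.
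\end{lemma}

\begin{proof}
If $\alpha$ is not surjective, then $\alpha(\Lambda)=2\Z$, because $\alpha(\alpha^\vee)=2$.
Then $\alpha$ is a long root in a component of type $C_n$, $n\ge1$.
The long roots of this component are of the form $\pm2e_1,\dots,\pm2e_n$ with $e_i\in\Hom(\Lambda,\Z)$,
and the $e_i$ restrict to a basis of the dual of the coroot lattice of the component.

Let $\Lambda_1$ be the sum of the coroot lattices of all such components,
and let $\Lambda_2$ be the common kernel of all the corresponding $e_i$.
Then $\Lambda=\Lambda_1\oplus\Lambda_2$ is a $\Gamma$-stable decomposition of the root datum.
It gives a decomposition $H=H_1\times H_2$ over $k$, with $H_2$ as required.
The group $H_1$ is a product of Weil restrictions of simply connected groups of type $C_n$,
and these are rational by the Cayley transform.
\end{proof}

From here to the end of Section~\ref{sec:ram}, we assume that $H$ is reductive, quasi-trivial, and satisfies \eqref{eq:P}.

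\begin{subsec}\label{ss:L}
Fix a finite $\Gamma$-stable set $\sL\subset\Lambda$ containing $\sM$ and all the coroots,
and such that $\sL\cap\Lambda^\Delta$ generates $\Lambda^\Delta$ for every subgroup $\Delta\subset\Gamma$.
Let $C$ be the kernel of the natural surjection $\Z[\sL]\to\Lambda$.
Then $H^1(\Delta,C)=0$ for all $\Delta$. Thus in the dual sequence
\begin{equation}\label{eq:flasque}
0\to\Hom(\Lambda,\Z)\to\Z^{\sL}\to F\to0
\end{equation}
the $\Gamma$-lattice $F=\Hom(C,\Z)$ is flasque.
For a maximal torus $T$ of $H_K$, the sequence \eqref{eq:flasque} and the homomorphism $\rho_T$ define a resolution
$$
1\to S_T\to Q_T\to T\to1
$$
as in \S\ref{ss:tori}, where $S_T$ has character group $F$.

For an extension $K$ of $k$ we set
$$
\Omega(K)=\bigcup_T RT(K)\subset H(K),
$$
where $T$ runs over the maximal tori of $H_K$.
This set is stable under inversion and conjugation.
\end{subsec}

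\begin{lemma}\label{lem:pi}
There exist an open subset $U_0$ of an affine space over $k$ and a morphism $\pi\colon U_0\to H$
such that $\pi(U_0(K))=\Omega(K)$ for every extension $K$ of $k$.
\end{lemma}

\begin{proof}
Let $B$ be the affine open set of regular semisimple elements in the Lie algebra of $H$.
Their centralizers form a $B$-torus $\mathscr T\subset H\times B$.
The monodromy of its cocharacter sheaf is contained in $\Gamma$,
so $\sL$ defines a finite \'etale cover $B'\to B$ and a homomorphism
$$
\mathscr Q:=R_{B'/B}\Gm\to\mathscr T
$$
whose fibres are the homomorphisms $Q_T\to T$.
Every maximal torus of $H_K$ is the centralizer of a point of $B(K)$.
Hence the image of $\mathscr Q(K)$ in $H(K)$ is $\Omega(K)$.

The scheme $\mathscr Q$ is open in a vector bundle over $B$.
Since $B$ is affine, this bundle is a quotient of a trivial bundle $B\times\A^n$.
We take for $U_0$ the preimage of $\mathscr Q$ in $B\times\A^n$.
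\end{proof}

\section{A Hasse principle for $R$-equivalence on maximal tori}\label{sec:HP}

\begin{definition}
A \emph{test subgroup} of $\Gamma$ is a subgroup which is either cyclic,
or of the form $\langle\gamma,s_\alpha\rangle$, where $\alpha$ is a root and $\gamma\in\Gamma$ fixes $\alpha$.
\end{definition}

\begin{proposition}\label{prop:vanishing}
Let $\xi\in H^2(\Gamma,F)$. If the restriction of $\xi$ to every test subgroup is zero, then $\xi=0$.
\end{proposition}

We first express the problem in terms of group extensions.

\begin{subsec}\label{ss:N}
Set $A=\Hom(\Lambda,\Q/\Z)$. Tensoring \eqref{eq:flasque} with $\Q/\Z$ gives an exact sequence
$$
0\to A\to(\Q/\Z)^{\sL}\to F\otimes\Q/\Z\to0 .
$$
We have $H^2(\Gamma,F)=H^1(\Gamma,F\otimes\Q/\Z)$.
Thus $\xi$ is represented by a homomorphic section $\Gamma\to(F\otimes\Q/\Z)\rtimes\Gamma$.
Let $N\subset(\Q/\Z)^{\sL}\rtimes\Gamma$ be the preimage of the image of this section.
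We obtain an extension
$$
1\to A\to N\to\Gamma\to1 .
$$

The group $(\Q/\Z)^{\sL}\rtimes\Gamma$ acts on the set $\sL\times\Q/\Z$:
the group $\Gamma$ acts on the first factor,
and a function $m\in(\Q/\Z)^{\sL}$ translates the fibre over $\lambda$ by $m(\lambda)$.
Suppose that $n\in N$ lies over $\gamma\in\Gamma$ and that $\gamma$ fixes $\lambda\in\sL$.
Then $n$ translates the fibre over $\lambda$ by an element $\chi(n,\lambda)\in\Q/\Z$.
For fixed $\lambda$, the function $\chi(\,\cdot\,,\lambda)$ is a homomorphism on the stabilizer of $\lambda$ in $N$,
and $\chi(a,\lambda)=a(\lambda)$ for $a\in A$.

We say that $n$ is \emph{neutral} if $\chi(n,\lambda)=0$ for all $\lambda\in\sL$ fixed by $\gamma$.
A conjugate of a neutral element is neutral.
By the choice of $\sL$, if $n$ is neutral and $a\in A$, then
\begin{equation}\label{eq:neutral}
an\text{ is neutral}\iff a(\Lambda^\gamma)=0 .
\end{equation}
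By a \emph{neutral section} over a subgroup $\Delta\subset\Gamma$
we mean a homomorphic section $\Delta\to N$ all of whose values are neutral.
\end{subsec}

\begin{lemma}\label{lem:criterion}
The restriction of $\xi$ to $\Delta$ is zero if and only if there is a neutral section over $\Delta$.
\end{lemma}

\begin{proof}
The restriction is zero if and only if $m\Delta m^{-1}\subset N$ for some $m\in(\Q/\Z)^{\sL}$.
In this case $\delta\mapsto m\delta m^{-1}$ is a neutral section.

Conversely, let $\sigma$ be a neutral section.
Choose a point of $\sL\times\Q/\Z$ over one element of each $\Delta$-orbit in $\sL$.
Since $\sigma$ is neutral, the union of the $\sigma(\Delta)$-orbits of these points
is the graph of a function $m\colon\sL\to\Q/\Z$.
The stabilizer of this graph is $m\Gamma m^{-1}$, hence $\sigma(\Delta)=m\Delta m^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vanishing}]
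We construct a neutral section over $\Gamma$ in four steps. Write $s_i=s_{\alpha_i}$.

\smallskip
\noindent\emph{Step 1: the simple reflections.}
By Lemma~\ref{lem:criterion}, each $s_i$ has a neutral lift $n_i$ with $n_i^2=1$.
By \eqref{eq:neutral} and \eqref{eq:P}, the neutral lifts of $s_i$
are the elements $(\alpha_i\otimes t)\,n_i$ with $t\in\Q/\Z$, and they are pairwise distinct.
For $a\in A$ we have
\begin{equation}\label{eq:conj}
a\,n_i\,a^{-1}=\bigl(\alpha_i\otimes a(\alpha_i^\vee)\bigr)\,n_i .
\end{equation}
The values $a(\alpha_i^\vee)$ can be prescribed arbitrarily.
Therefore $A$ acts transitively, by conjugation,
on the set of all $r$-tuples of neutral lifts of $(s_1,\dots,s_r)$.

\smallskip
\noindent\emph{Step 2: the Coxeter relations.}
Let $i\ne j$ and let $m$ be the order of $s_is_j$. We show that $(n_in_j)^m=1$.

Suppose that $m=2$ or $3$.
If $m=2$, then $\langle s_i,s_j\rangle$ is a test subgroup; if $m=3$, then its Sylow subgroups are cyclic.
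In both cases $\xi$ vanishes on $\langle s_i,s_j\rangle$.
Thus some pair of neutral lifts satisfies the relation, and by Step~1 every pair does.

Suppose that $m=4$ or $6$, and set $z=(n_in_j)^{m/2}$.
Then $z^2\in A$. Since $n_i$ and $n_j$ are involutions, we have $n_izn_i^{-1}=z^{-1}$.
Hence $z^2n_i=zn_iz^{-1}$ is neutral, and by \eqref{eq:neutral} the character $z^2$ vanishes on $\ker\alpha_i$.
In the same way it vanishes on $\ker\alpha_j$.
It remains to check that $\ker\alpha_i+\ker\alpha_j=\Lambda$,
and for this it suffices that the map $(\alpha_i,\alpha_j)\colon\Lambda\to\Z^2$ be surjective.
If $m=6$, the images of $\alpha_i^\vee$ and $\alpha_j^\vee$ already generate $\Z^2$.
If $m=4$ and $\alpha_j$ is the long root, these images are $(2,-2)$ and $(-1,2)$.
They generate $\Z\oplus2\Z$, and we conclude by \eqref{eq:P}.

Thus $s_i\mapsto n_i$ extends to a homomorphism $\sigma\colon W\to N$.

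\smallskip
\noindent\emph{Step 3: the group $\Theta$.}
Let $N_\Theta$ be the group of those $n\in N$ which lie over some $\theta\in\Theta$
and satisfy $n\,n_i\,n^{-1}=n_{\theta(i)}$ for all $i$.
By Step~1 the homomorphism $N_\Theta\to\Theta$ is surjective.
By \eqref{eq:conj} its kernel consists of the characters $a\in A$ vanishing on all the $\alpha_i^\vee$.
By Lemma~\ref{lem:basis}, evaluation on $\sM$ identifies this kernel with $(\Q/\Z)^{\sM}$.
Hence the stabilizer of the set $\sM\times\{0\}$ in $N_\Theta$ maps isomorphically onto $\Theta$.
In this way we extend $\sigma$ to a homomorphic section
$$
\sigma\colon\Gamma=W\rtimes\Theta\to N .
$$

We claim that
\begin{equation}\label{eq:basis}
\chi(\sigma(\theta),b)=0\quad
\text{whenever $\theta\in\Theta$ fixes $b\in\{\alpha_1^\vee,\dots,\alpha_r^\vee\}\cup\sM$.}
\end{equation}
For $b\in\sM$ this holds by construction.
Let $b=\alpha_i^\vee$.
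Then $\langle\theta,s_i\rangle$ is a test subgroup, so there is a neutral section $\sigma'$ over it.
After conjugating by an element of $A$, we may assume that $\sigma'(s_i)=n_i$.
Write $\sigma'(\theta)=a\,\sigma(\theta)$ with $a\in A$.
Both $\sigma'(\theta)$ and $\sigma(\theta)$ commute with $n_i$,
hence so does $a$, and $a(\alpha_i^\vee)=0$ by \eqref{eq:conj}.
Thus $\chi(\sigma(\theta),b)=\chi(\sigma'(\theta),b)=0$.

\smallskip
\noindent\emph{Step 4: the section $\sigma$ is neutral.}
Let $\theta\in\Theta$.
Choose a neutral section $\sigma'$ over $\langle\theta\rangle$, and write $\sigma'(\theta)=a\,\sigma(\theta)$.
Then for $d\ge1$ we have
$$
\sigma'(\theta^d)=(a+\theta a+\dots+\theta^{d-1}a)\,\sigma(\theta^d).
$$
Let $b$ belong to the basis of Lemma~\ref{lem:basis}, and let $d$ be the length of its $\langle\theta\rangle$-orbit.
Applying $\chi(\,\cdot\,,b)$ to the last formula and using \eqref{eq:basis} for $\theta^d$, we get
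$$
a(b+\theta b+\dots+\theta^{d-1}b)=0 .
$$
These orbit sums generate $\Lambda^\theta$. By \eqref{eq:neutral}, the element $\sigma(\theta)$ is neutral.

Now let $\lambda\in\sL$. We must show that $\chi(\sigma(\gamma),\lambda)=0$
for all $\gamma$ in the stabilizer $\Gamma_\lambda$.
Conjugating by $\sigma(W)$, we may assume that $\lambda$ is dominant.
If $w\theta\lambda=\lambda$ with $w\in W$ and $\theta\in\Theta$,
then $\theta\lambda$ is dominant and $W$-conjugate to $\lambda$, so $\theta\lambda=\lambda$ and $w\lambda=\lambda$.
Therefore $\Gamma_\lambda$ is generated by simple reflections and elements of $\Theta$.
The section $\sigma$ takes neutral values on these generators, and our assertion follows.

By Lemma~\ref{lem:criterion}, we have $\xi=0$.
\end{proof}

\begin{corollary}\label{cor:HP}
Let $T$ be a maximal $k$-torus of $H$.
Assume that for every test subgroup $\Delta\subset\Gamma$ there is a place $v$ of $k$
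such that the image of $\rho_{T_{k_v}}$ is conjugate to $\Delta$ in $\Gamma$.
Then the map $T(k)/R\to\prod_vT(k_v)/R$ is injective.
\end{corollary}

\begin{proof}
The image of $\rho_T$ meets every conjugacy class of $\Gamma$, so it equals $\Gamma$ by Jordan's lemma.
Thus $\Gamma$ is the Galois group of the splitting field of $T$,
and every test subgroup is a decomposition group $\Gamma_w$ at some place $w$ of that field.
By \S\ref{ss:tori}, the kernel in question is
$$
\ker\Bigl[H^1(k,S_T)\to\prod_vH^1(k_v,S_T)\Bigr].
$$
By Tate's theorem \cite[Thm.~6.10]{PR}, it is dual to
$$
\ker\Bigl[H^2(\Gamma,F)\to\prod_wH^2(\Gamma_w,F)\Bigr],
$$
which is zero by Proposition~\ref{prop:vanishing}.
\end{proof}

Each of the local conditions in Corollary~\ref{cor:HP} can be realized.

\begin{lemma}\label{lem:realize}
Let $\Delta$ be a test subgroup.
For infinitely many places $v$ there is a maximal torus $T_v$ of $H_{k_v}$
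such that the image of $\rho_{T_v}$ is conjugate to $\Delta$.
\end{lemma}

\begin{proof}
Write $\Delta=\langle\gamma,s\rangle$, where $s$ is either $1$ or a reflection commuting with $\gamma$.
By Chebotarev's theorem there are infinitely many finite places $v$ with the following properties:
the group $H_{k_v}$ is quasi-split,
and for a suitable embedding $\kbar\hookrightarrow\kbar_v$
the homomorphism $\Gal(\kbar_v/k_v)\to\Theta$ is unramified and takes Frobenius to the image of $\gamma$.
The maximal unramified extension and a ramified quadratic extension of $k_v$
define a surjection $\Gal(\kbar_v/k_v)\to\widehat\Z\times\Z/2\Z$.
Sending $(1,0)$ to $\gamma$ and $(0,1)$ to $s$,
we obtain a homomorphism $\rho\colon\Gal(\kbar_v/k_v)\to\Gamma$ with image $\Delta$,
lifting the homomorphism to $\Theta$.

Such a lifting is a $1$-cocycle with values in the Weyl group of the quasi-split group $H_{k_v}$.
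By a theorem of Gille \cite{G04} and Raghunathan \cite{Ra},
every such cocycle is the type of a maximal torus; that is, $\rho=\rho_{T_v}$ for some $T_v$.
\end{proof}

\section{Points over the completions}\label{sec:local}

\begin{subsec}\label{ss:open}
Let $T$ be a maximal torus of $H_{k_v}$.
We denote by $\Omega_T$ the set of $H(k_v)$-conjugates of the regular elements of $RT(k_v)$.
The conjugation map $H\times T\to H$ is smooth at $(y,t)$ for regular $t$, and $RT(k_v)$ is open in $T(k_v)$.
Hence $\Omega_T$ is a nonempty open subset of $H(k_v)$.
If $h\in\Omega_T$, then $T_h$ is conjugate to $T$ over $k_v$, and $h\in RT_h(k_v)$.
\end{subsec}

\begin{lemma}\label{lem:reflection}
Let $v$ be a finite place whose residue characteristic $p$ does not divide $|\Gamma|$.
Let $T$ be a maximal torus of $H_{k_v}$ such that the image of the inertia group under $\rho_T$
is generated by a reflection $s_\alpha$.
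If $h\in T(k_v)$ lies in a compact subgroup of $H(k_v)$, then $h\in RT(k_v)$.
\end{lemma}

\begin{proof}
The closure of the group generated by $h$ is procyclic and has an open pro-$p$ subgroup.
Write accordingly $h=h_0h_1$, where $h_0$ has finite order prime to $p$
and $h_1$ lies in a pro-$p$ subgroup of $T(k_v)$.
Then $h_1$ is a $|\Gamma|$-th power in $T(k_v)$, so $h_1\in RT(k_v)$ by \S\ref{ss:tori}(a).

The Galois group normalizes $\langle s_\alpha\rangle$, hence it preserves $\{\pm\alpha\}$.
By \eqref{eq:P}, the kernel $T_1$ of $\alpha$ is a $k_v$-subtorus of $T$.
It is unramified, because $s_\alpha$ fixes its cocharacters.
Thus $T_1(k_v)\subset RT(k_v)$ by \S\ref{ss:tori}(b).

It remains to show that $h_0\in T_1(k_v)$.
By Lemma~\ref{lem:basis} there is a character $\omega$ of $T$ with $\omega(\alpha^\vee)=1$.
The value $\omega(h_0)$ is a root of unity of order prime to $p$, so it is fixed by inertia.
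Therefore
$$
\omega(h_0)=(s_\alpha\omega)(h_0)=\omega(h_0)\,\alpha(h_0)^{-1},
$$
and $\alpha(h_0)=1$.
\end{proof}

The next lemma is needed only when $H\tor\ne1$. It is an instance of Gille's method \cite{G97}.
Write $H\tor=\prod_iR_{E_i/k}\Gm$ with number fields $E_i$.
We call an element of $H\tor(k)=\prod_iE_i^\times$ totally positive if all its components are.

\begin{lemma}\label{lem:norms}
The group $\nu(RH(k))$ contains all totally positive elements of $H\tor(k)$.
\end{lemma}

\begin{proof}
We use the norm principle of Gille and Merkurjev (\cite[Thm.~3.9]{Me}, cf.~\cite{G97}):
for every finite extension $L/k$ we have
$$
N_{L/k}\bigl(\nu(RH(L))\bigr)\subset\nu(RH(k)).
$$
If $H_L$ is quasi-split, then $\nu(RH(L))=H\tor(L)$ by Lemma~\ref{lem:basis}.
So let $E=E_i$ and let $a\in E^\times$ be totally positive.
It suffices to find a finite extension $L/E$ such that $H_L$ is quasi-split and $a\in N_{L/E}(L^\times)$.

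Let $Z$ be the centre of $H\sss$, and set $n=2\,|\Theta|\,|Z(\kbar)|$.
If $w$ is a finite place of $E$ and $L'/E_w$ has degree $n$, then $H_{L'}$ is quasi-split.
Indeed, by Kneser's theorem it is enough that the restriction map $H^2(E_w,Z)\to H^2(L',Z)$ be zero.
This map is dual to the corestriction $H^0(L',\widehat Z)\to H^0(E_w,\widehat Z)$.
The latter is zero by the choice of $n$, because the Galois group acts on the character group $\widehat Z$ through $\Theta$.

Choose a central division $E$-algebra $D$ of degree $n$ which is ramified at all real places,
and which remains a division algebra at every finite place where $H_E$ is not quasi-split.
By the Hasse--Schilling theorem, $a$ is a reduced norm from $D$,
hence a norm from a maximal subfield $L\subset D$.
The field $L$ is totally imaginary, and it has local degree $n$ at the finite places just mentioned.
Thus $H_L$ is quasi-split at every place.
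By the Hasse principle for adjoint groups \cite[Thm.~6.22]{PR}, it is quasi-split.
\end{proof}

\begin{proposition}\label{prop:psi}
There exist an open subset $U_1$ of an affine space over $k$ and a morphism $\psi\colon U_1\to H$
such that $\psi(U_1(k_v))=H(k_v)$ for every finite place $v$.
\end{proposition}

\begin{proof}
Let $v$ be a finite place, and write $K=k_v$.

Suppose first that $H_K$ is quasi-split.
Let $U^-TU^+$ be a big cell; then $T(K)\subset\Omega(K)$ by Lemma~\ref{lem:basis}.
We can write a $K$-point of the big cell as
$$
u^-tu^+=(u^-a)(a^{-1}tu^+),
$$
where $a\in T(K)$ is chosen so that $a$ and $a^{-1}t$ are regular.
The two factors are conjugate over $K$ to $a$ and $a^{-1}t$, so they belong to $\Omega(K)$.
Every element of $H(K)$ is a product of two $K$-points of the big cell.
Thus it is a product of four elements of $\Omega(K)$.

Now let $v$ be one of the finitely many remaining finite places.
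Let $J\subset H(K)$ be the subgroup generated by $\Omega(K)$.
It is normal, and it is open by \S\ref{ss:open}.
We show that $J$ contains $G(K)$ for every almost $K$-simple factor $G$ of $H\sss_K$.

If $G$ is isotropic, this follows from the theorems of Tits and Platonov,
by which every proper normal subgroup of $G(K)$ is central, see \cite[\S7.2]{PR}.
If $G$ is anisotropic, then $G(K)=\SL_1(D)$ for a division algebra $D$ over a finite extension of $K$,
see \cite[Thm.~6.5]{PR}.
By Hilbert's Theorem~90, the norm one group $L^1$ of any cyclic maximal subfield $L\subset D$
is contained in $\Omega(K)$.
This settles the case $\deg D=2$.
If $\deg D>2$, take $L$ unramified.
By Riehm's results (\cite{Ri}, see \cite[\S1.4]{PR}),
the commutator subgroup of $\SL_1(D)$ is a pro-$p$ group, and together with $L^1$ it generates $\SL_1(D)$.
Hence $G(K)/(J\cap G(K))$ is a perfect finite $p$-group, and so it is trivial.

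Thus $H\sss(K)\subset J$.
By \S\ref{ss:tori}(c), the subgroup $\nu(J)$ is open and of finite index in $H\tor(K)$.
The totally positive elements of $H\tor(k)$ are dense in $H\tor(K)$.
By Lemma~\ref{lem:norms} we can therefore choose a finite set $\{h_1,\dots,h_l\}\subset RH(k)$,
stable under inversion, such that for each of our finitely many places the set
$$
\Omega'_v=\Omega(k_v)\cup\{h_1,\dots,h_l\}
$$
generates $H(k_v)$.

The set $\Omega'_v$ is symmetric, contains $1$, and has nonempty interior.
Hence every compact subset of $H(k_v)$ is contained in some power $(\Omega'_v)^j$.
Let $T_s$ be a maximal split torus of $H_{k_v}$; then $T_s(k_v)\subset\Omega(k_v)$.
By the Cartan decomposition \cite[3.3.3]{Ti79}, we have $H(k_v)=C_v\,T_s(k_v)\,C_v$ for a compact set $C_v$.
It follows that there is an integer $m\ge4$ such that $H(k_v)=(\Omega'_v)^m$ for all finite $v$.

For each $j$ choose a morphism $c_j$ from an open subset of $\A^1_k$ to $H$ with $c_j(0)=1$ and $c_j(1)=h_j$.
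With $\pi$ as in Lemma~\ref{lem:pi}, consider the morphism
$$
(u,t_1,\dots,t_l)\mapsto\pi(u)\,c_1(t_1)\cdots c_l(t_l).
$$
Its image on $k_v$-points contains $\Omega'_v$.
We take for $\psi$ the product of $m$ copies of this morphism, in independent variables.
\end{proof}

\section{Ramification of centralizers}\label{sec:ram}

\begin{subsec}\label{ss:phi}
Let $\psi\colon U_1\to H$ be as in Proposition~\ref{prop:psi}, with $U_1\subset\A^d$.
The morphism $\psi$ is dominant, so it is smooth on a dense open subset $U_2\subset U_1$.
Fix $g\in H(k)$. Set $X=U_2\times U_2\subset\A^{2d}$ and define
$$
\varphi\colon X\to H,\qquad\varphi(x_1,x_2)=g\,\psi(x_1)\,\psi(x_2).
$$
The morphism $\varphi$ is smooth, and $\varphi(X(k_v))$ is dense in $H(k_v)$ for every finite place $v$.

Let $V\subset X$ be the dense open set of those $x$ for which $\varphi(x)$ is regular semisimple.
The tori $T_{\varphi(x)}$ form a torus over $V$.
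It is split by a connected Galois \'etale cover $V'\to V$,
whose group $\Gamma'\subset\Gamma$ is the monodromy group of the cocharacter sheaf.
\end{subsec}

We wish to find the ramification of this cover along the divisors of $\A^{2d}$.
The following lemma deals with the poles of $\varphi$.

\begin{lemma}\label{lem:pole}
Let $\lambda\in\Lambda$. There is a dense open subset $H_\lambda\subset H_\kbar$ with the following property.
Let $E\supset\kbar$ be an algebraically closed field,
and let $u\in H(E[[\varpi]])$ be an element whose reduction lies in $H_\lambda(E)$.
Then $\lambda(\varpi)u$ is conjugate over $E((\varpi))$ to a point of $T_0$.
\end{lemma}

\begin{proof}
Let $M$ be the centralizer of $\lambda$, and let $M\rs$ be its set of regular semisimple elements.
Let $U^+$ and $U^-$ be the unipotent subgroups corresponding to the roots with $\alpha(\lambda)>0$ and $\alpha(\lambda)<0$.
We set $H_\lambda=U^+M\rs U^-$.

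Write $z=\lambda(\varpi)$.
The maps $p\mapsto zpz^{-1}$ on $U^+$ and $q\mapsto z^{-1}qz$ on $U^-$
are defined over $E[[\varpi]]$ and are trivial modulo $\varpi$.
Hence the formula
$$
e(p,m,q)=(z^{-1}q^{-1}z)\,p\,m\,(zp^{-1}z^{-1})\,q
$$
defines a morphism $e\colon U^+\times M\times U^-\to H$ over $E[[\varpi]]$.
Its reduction is the open immersion $(p,m,q)\mapsto pmq$.
By Hensel's lemma we have $u=e(p,m,q)$ for some points $p,m,q$ over $E[[\varpi]]$,
where the reduction of $m$ lies in $M\rs$. Then
$$
zu=y\,(zm)\,y^{-1},\qquad\text{where}\quad y=q^{-1}zpz^{-1}.
$$
The conjugation map $M\times(T_0\cap M\rs)\to M\rs$ is smooth and surjective.
By Hensel's lemma again, $m$ is conjugate under $M(E[[\varpi]])$ to a point of $T_0$.
Since $z$ is central in $M$, the same is true of $zm$.
\end{proof}

\begin{proposition}\label{prop:inertia}
Let $D\subset\A^{2d}$ be a prime divisor, and let $I\subset\Gamma'$ be an inertia group of the cover $V'\to V$ at $D$.
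\begin{enumerate}
\item[(i)] If $D\cap X=\emptyset$, then $I=1$.
\item[(ii)] If $D\cap X\ne\emptyset$, then $I$ is trivial or generated by a reflection.
\end{enumerate}
\end{proposition}

\begin{proof}
We may extend scalars to $\kbar$ and replace $D$ by one of its components.
Let $h=g\,\psi(x_1)\psi(x_2)$ be the value of $\varphi$ at the generic point.

(i) We have $D=D_1\times\A^d$ or $D=\A^d\times D_1$ for a prime divisor $D_1\subset\A^d$.
Consider the first case; the second is treated in the same way.
Let $\varpi$ be a uniformizer at $D_1$, and let $E_1$ be an algebraic closure of $\kbar(D_1)$.
Completion at $D_1$ gives an embedding $\kbar(x_1)\subset E_1((\varpi))$.
By the Cartan decomposition we can write
$$
\psi(x_1)=a\,\lambda(\varpi)\,b\qquad\text{with}\quad a,b\in H(E_1[[\varpi]]),\quad\lambda\in\Lambda .
$$
Let $E$ be an algebraic closure of $E_1(x_2)$.
Over $E((\varpi))$ the element $h$ is conjugate to $\lambda(\varpi)u$, where $u=b\,\psi(x_2)\,g\,a$.
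Since $\psi$ is dominant, the reduction of $u$ is a generic point of $H$ over $E_1$,
and so it lies in $H_\lambda$.
By Lemma~\ref{lem:pole}, the torus $T_h$ splits over $E((\varpi))$.
The valuation of this field extends the valuation of $D$ with ramification index $1$. Hence $I=1$.

(ii) Let $c\colon H_\kbar\to T_0/W$ be the adjoint quotient.
All its fibres have the same dimension \cite{St}, and $\varphi$ is smooth.
Hence $c\circ\varphi$ takes the generic point of $D$ to a point of codimension at most $1$.

Over an algebraic closure of the completion of $\kbar(x_1,x_2)$ at $D$,
conjugate $h$ to a point $t$ of $T_0$.
The point $t$ is integral, because $h$ is integral and $T_0\to T_0/W$ is finite.
Its reduction $\bar t$ is a point of codimension at most $1$ in $T_0$.
An element of the inertia group acts on $t$ through the corresponding element of $W$,
and it acts trivially on the residue field.
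Thus $I\subset W$ fixes $\bar t$.
It follows that $T_0^I$ has codimension at most $1$ in $T_0$,
so $I$ fixes pointwise a hyperplane in $\Lambda\otimes\Q$.
A subgroup of $W$ with this property is trivial or generated by a reflection.
\end{proof}

For a finite set $\Sigma$ of places containing the archimedean ones,
we denote by $\sO_\Sigma$ the ring of $\Sigma$-integers of $k$.
We denote by $\sO_v$ the ring of integers of $k_v$.

\begin{corollary}\label{cor:spread}
There exist such a set $\Sigma$ and an open subscheme $\mathscr W\subset\A^{2d}_{\sO_\Sigma}$
with the following properties.
\begin{enumerate}
\item[(a)] The complement of $\mathscr W_k$ in $\A^{2d}_k$ has codimension at least $2$.
\item[(b)] For every $v\notin\Sigma$ the set $\mathscr W(\sO_v)$ is nonempty.
\item[(c)] If $v\notin\Sigma$ and $x\in\mathscr W(\sO_v)\cap V(k_v)$, then $\varphi(x)\in RT_{\varphi(x)}(k_v)$.
\end{enumerate}
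\end{corollary}

\begin{proof}
Let $Y$ be the normalization of $\A^{2d}_k$ in $V'$.
Choose $\Sigma$, containing the places dividing $|\Gamma|$, so large that the following holds.
The scheme $Y$ extends to a finite $\A^{2d}_{\sO_\Sigma}$-scheme $\mathscr Y$ with an action of $\Gamma'$.
The morphism $\varphi$ extends to a morphism $\mathscr X\to\mathscr H$,
where $\mathscr X\subset\A^{2d}_{\sO_\Sigma}$ is open with generic fibre $X$,
and $\mathscr H$ is an affine group scheme of finite type over $\sO_\Sigma$ with generic fibre $H$.

For a nontrivial subgroup $I\subset\Gamma'$, let $\mathscr Z_I\subset\A^{2d}_{\sO_\Sigma}$
be the image of the fixed locus $\mathscr Y^I$; it is closed.
We define $\mathscr W$ by removing from $\A^{2d}_{\sO_\Sigma}$
the sets $\mathscr Z_I\smallsetminus\mathscr X$ for $I$ generated by a reflection,
and the sets $\mathscr Z_I$ for all other nontrivial $I$.
If the generic fibre of $\mathscr Z_I$ contains a prime divisor $D$,
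then $I$ is contained in an inertia group at $D$.
Thus (a) follows from Proposition~\ref{prop:inertia}.
After enlarging $\Sigma$, some $k$-point of $\mathscr W_k$ extends to an $\sO_\Sigma$-point of $\mathscr W$,
which gives (b).

Let $v$ and $x$ be as in (c), and set $T=T_{\varphi(x)}$.
Choose a point $y\in V'(\kbar_v)$ over $x$.
The Galois group of $k_v$ acts on $y$ through $\rho_T$; let $I\subset\Gamma'$ be the image of the inertia group.
Since $\mathscr Y$ is finite over $\A^{2d}_{\sO_\Sigma}$, the point $y$ is integral, and $I$ fixes its reduction.

If $I=1$, then $T$ splits over a cyclic extension, and we apply \S\ref{ss:tori}(b).
If $I\ne1$, then the reduction of $x$ lies in $\mathscr Z_I\cap\mathscr W$.
By the definition of $\mathscr W$, the group $I$ is generated by a reflection and $x\in\mathscr X(\sO_v)$.
Then $\varphi(x)$ lies in the compact group $\mathscr H(\sO_v)$, and we apply Lemma~\ref{lem:reflection}.
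\end{proof}

\section{Rational points of a quasi-trivial group}\label{sec:main}

We shall use the following form of strong approximation.

\begin{lemma}[{\cite[Prop.~3.6]{CX}, \cite[Lemma~1.1]{Wei}}]\label{lem:SA}
The complement of a closed subset of codimension at least $2$ in an affine space over $k$
satisfies strong approximation off the archimedean places. \qed
\end{lemma}

We can now prove our main result.

\begin{theorem}\label{th:main}
Let $H$ be a quasi-trivial group over a number field $k$.
Then there exist an open subset $U$ of an affine space over $k$ and a $k$-morphism $f\colon U\to H$
such that $f(U(k))=H(k)$.
\end{theorem}

\begin{proof}
As a variety, $H$ is the product of its largest reductive quotient and an affine space,
so we may assume that $H$ is reductive.
The theorem holds for a $k$-rational group $H_1$.
Indeed, let $U'\subset H_1$ be a dense open subset isomorphic to an open subset of an affine space;
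then $H_1(k)=U'(k)\cdot U'(k)$.
By Lemma~\ref{lem:typeC} we may therefore assume that $H$ satisfies \eqref{eq:P}.

Let $\pi\colon U_0\to H$ and $\psi\colon U_1\to H$ be as in Lemma~\ref{lem:pi} and Proposition~\ref{prop:psi}.
We set $U=U_0\times U_1\times U_1$ and
$$
f(u,x_1,x_2)=\pi(u)\,\psi(x_2)^{-1}\,\psi(x_1)^{-1}.
$$
Let $g\in H(k)$; we show that $g\in f(U(k))$.
Let $\varphi$, $V$, $\Sigma$ and $\mathscr W$ be associated with $g$ as in \S\ref{ss:phi} and Corollary~\ref{cor:spread}.

By Lemma~\ref{lem:realize}, we can choose for each test subgroup $\Delta\subset\Gamma$
a place $v_\Delta\notin\Sigma$ and a maximal torus $T_{v_\Delta}$ of $H$ over $k_{v_\Delta}$
whose Galois image is conjugate to $\Delta$, the places $v_\Delta$ being pairwise distinct.
Let $\Sigma'$ be the union of $\Sigma$ and the set of these places.
For each finite place $v\in\Sigma$ we choose any maximal torus $T_v$ of $H_{k_v}$.

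For a finite place $v\in\Sigma'$, the set $\Omega_{T_v}$ of \S\ref{ss:open} is open and nonempty,
and $\varphi(X(k_v))$ is dense in $H(k_v)$.
Hence $\varphi^{-1}(\Omega_{T_v})$ is a nonempty open subset of $V(k_v)$, and so it meets $\mathscr W(k_v)$.
By Lemma~\ref{lem:SA} and Corollary~\ref{cor:spread}(a),(b), there is a point $x=(x_1,x_2)\in\mathscr W(k)$ such that
$$
x\in\varphi^{-1}(\Omega_{T_v})\ \text{ for all finite }v\in\Sigma',
\qquad
x\in\mathscr W(\sO_v)\ \text{ for all }v\notin\Sigma'.
$$
In particular, $x\in V(k)$. Set $h=\varphi(x)$ and $T=T_h$.

We have $h\in RT(k_v)$ for every place $v$.
For archimedean $v$ this follows from \S\ref{ss:tori}(b),
for finite $v\in\Sigma'$ from \S\ref{ss:open},
and for $v\notin\Sigma'$ from Corollary~\ref{cor:spread}(c).
Moreover, $T$ is conjugate to $T_{v_\Delta}$ over $k_{v_\Delta}$ for every test subgroup $\Delta$.
By Corollary~\ref{cor:HP} we conclude that $h\in RT(k)$.

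By Lemma~\ref{lem:pi}, we have $h=\pi(u)$ for some $u\in U_0(k)$.
Since $h=g\,\psi(x_1)\psi(x_2)$, we obtain $g=f(u,x_1,x_2)$.
\end{proof}

\begin{corollary}\label{cor:sc}
Let $H$ be a quasi-trivial group over a number field $k$, for example a simply connected semisimple group.
Then $H(k)/R=1$.
\end{corollary}

\begin{proof}
Any two $k$-points of $U$ lie on a line, so their images under $f$ are $R$-equivalent.
\end{proof}

\section{$R$-equivalence on a connected group}\label{sec:general}

\begin{subsec}\label{ss:res}
Let $G$ be a connected $k$-group, and let
$$
1\to S\to H\to G\to1
$$
be a flasque resolution \cite[\S3]{CT08}.
For an extension $K$ of $k$ we have an exact sequence
\begin{equation}\label{eq:delta}
H(K)\to G(K)\xrightarrow{\ \delta\ }H^1(K,S)\to H^1(K,H),
\end{equation}
in which $\delta$ is a homomorphism. We recall two known facts.
\begin{enumerate}
\item[(a)] The map $\delta$ is trivial on $RG(K)$, because $S$ is flasque; see \cite[\S8]{CT08}.
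\item[(b)] The map $H^1(k,H)\to\prod_{v\text{ real}}H^1(k_v,H)$ has trivial kernel.
This follows from the Hasse principle of Kneser, Harder and Chernousov; see \cite[\S9]{CT08}.
\end{enumerate}
\end{subsec}

\begin{theorem}\label{th:general}
Let $G$ be a connected group over a number field $k$, and let $S$ be as in \S\ref{ss:res}.
Then $\delta$ induces an isomorphism $G(k)/R\overset{\sim}{\to}H^1(k,S)$.
Every $R$-equivalence class in $G(k)$ is of the form $f(U(k))$
for a $k$-morphism $f\colon U\to G$, where $U$ is open in an affine space.
\end{theorem}

\begin{proof}
By \eqref{eq:delta}, the kernel of $\delta$ is the image of $H(k)$.
It is contained in $RG(k)$ by Corollary~\ref{cor:sc}, and it contains $RG(k)$ by \S\ref{ss:res}(a).
Thus $RG(k)$ is the image of $H(k)$, and the second assertion follows from Theorem~\ref{th:main} by translation.

Since $S$ is flasque, we have $H^1(k_v,S)=0$ for every real place $v$.
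By \S\ref{ss:res}(b), the map $H^1(k,S)\to H^1(k,H)$ is trivial. Hence $\delta$ is surjective.
\end{proof}

\begin{corollary}\label{cor:sequence}
Let $G$ and $S$ be as in Theorem~\ref{th:general}, and let $\widehat S$ be the character group of $S$.
\begin{enumerate}
\item[(i)] The group $G(k)/R$ is finite and abelian,
and up to isomorphism it depends only on the Galois module $\pi_1(G)$.
In particular, it does not change under inner twisting.
\item[(ii)] There is an exact sequence
$$
0\to\ker^1(k,S)\to G(k)/R\to\bigoplus_vG(k_v)/R\to\Hom\bigl(H^1(k,\widehat S),\Q/\Z\bigr),
$$
where $\ker^1(k,S)$ denotes the Tate--Shafarevich group of $S$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The group $H^1(k,S)$ is finite by \cite[Th.~1]{CTS}.
The torus $S$ is determined by $\pi_1(G)$ up to multiplication by quasi-trivial tori, see \cite[\S6]{CT08}.

(ii) For every place $v$ the map $\delta$ induces an isomorphism $G(k_v)/R\cong H^1(k_v,S)$.
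For finite $v$ see \cite[\S8]{CT08}.
For archimedean $v$ both groups are trivial:
every $R$-equivalence class in a reductive group contains a semisimple element, and \S\ref{ss:tori}(b) applies.
By Theorem~\ref{th:general}, our sequence is therefore a part of the Poitou--Tate sequence of the torus $S$.
\end{proof}

\end{document}
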